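\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\En}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\bt}{\beta_1^{(2)}}

\begin{document}

\title{On automorphism groups of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the automorphism group of every finitely presented group $G$ with positive first $\ell^2$-Betti number is acylindrically hyperbolic. It follows that a group containing $G$ as a normal subgroup is acylindrically hyperbolic if and only if the centralizer of $G$ is finite. In particular, these results apply to all groups of deficiency at least $2$.
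\end{abstract}

\section{Introduction}

A group is called \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a hyperbolic space \cite{Osi16}. Osin \cite{Osi15} linked this condition to the first $\ell^2$-Betti number. He showed that a finitely presented group $G$ with $\bt(G)>0$ is acylindrically hyperbolic provided that it maps onto $\mathbb Z$, and he asked whether this proviso is needed.

Such a group has finite center, and infinite normal subgroups inherit acylindrical hyperbolicity. Hence acylindrical hyperbolicity of $\Aut(G)$ is a stronger conclusion, and it gives information about all extensions with kernel $G$. It was established by Genevois \cite{Gen} for one-ended hyperbolic groups, and by Genevois and Horbez \cite{GH} for finitely generated groups with infinitely many ends and for groups hyperbolic relative to virtually polycyclic subgroups. See \cite{SV} for a recent further class. In these results one starts with a splitting or some other geometric structure on $G$. The splitting used in \cite{Osi15} depends on the map to $\mathbb Z$ and need not be preserved by automorphisms. We show that the numerical condition alone suffices.

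\begin{thm}\label{main}
Let $G$ be a finitely presented group with $\bt(G)>0$. Then $\Aut(G)$ is acylindrically hyperbolic.
\end{thm}

There is no assumption on torsion or on the quotients of $G$. Finite presentability cannot be weakened to finite generation, because there are finitely generated torsion groups with positive first $\ell^2$-Betti number \cite{LO}.

\begin{cor}\label{cor1}
Let $G$ be a finitely presented normal subgroup of a group $H$, and suppose that $\bt(G)>0$. Then $H$ is acylindrically hyperbolic if and only if the centralizer of $G$ in $H$ is finite.
\end{cor}

The case $H=G$ gives Osin's theorem without the map to $\mathbb Z$. The main interest of the corollary lies in the case where $G$ has infinite index. Then $\bt(H)=0$, so $H$ is out of reach of any criterion that requires positivity of $\bt(H)$. Here is an example.

\begin{cor}\label{cor2}
Let $G$ be a finitely presented group with $\bt(G)>0$ and let $\phi\in\Aut(G)$. The mapping torus $G\rtimes_\phi\mathbb Z$ is acylindrically hyperbolic if and only if $\phi$ has infinite order in $\operatorname{Out}(G)$.
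\end{cor}

We also record two standard consequences.

\begin{cor}\label{cor3}
Let $G$ be a finitely presented group with $\bt(G)>0$, for instance a group of deficiency at least $2$. Then the following hold.
\begin{enumerate}
\item[(a)] $\Aut(G)$ is $SQ$-universal.
\item[(b)] The space of $\Aut(G)$-invariant homogeneous quasimorphisms on $G$ is infinite-dimensional.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{main} is based on functions of finite Dirichlet energy. A length--area estimate shows that the effective resistance metric on $G$ is hyperbolic. We then ask how far automorphisms can displace the generators in this metric. If the displacement is bounded, we find a function whose energy is small for all markings of $G$ simultaneously. Its images under $\Aut(G)$ do not cross each other, and a variant of Bowditch's annulus construction \cite{Bow} turns them into a hyperbolic $\Aut(G)$-space. If the displacement is unbounded, the method of Bestvina and Paulin \cite{Bes,Pau} and the Rips theory give a splitting over a subgroup on which the $\ell^2$-cohomology of $G$ vanishes. We make this splitting canonical by combining the cocycle technique of Peterson and Thom \cite{PT} with the trees of cylinders of Guirardel and Levitt \cite{GL11}.

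\section{Preliminaries}

Throughout, $G$ is finitely presented, $\bt(G)>0$, and $\Gamma=\Aut(G)$. In particular, $G$ is non-amenable and has finite center. We write $\iota_g$ for conjugation by $g$.

\paragraph{Hyperbolic spaces.}
A loxodromic element $u$ of a group acting on a geodesic hyperbolic space is \emph{WPD} if, for a base point $o$, every $r$, and all sufficiently large $N$, only finitely many elements move both $o$ and $u^No$ by at most $r$. The stabilizer of the pair of limit points $\{u^+,u^-\}$ is then virtually cyclic \cite[Lemma 6.5]{DGO}. A group that has such an element and is not virtually cyclic is acylindrically hyperbolic \cite[Theorem 1.2]{Osi16}.

A metric space $M$ satisfying Gromov's four-point condition embeds equivariantly in its injective hull, which is geodesic and hyperbolic \cite[Proposition 1.3]{Lang}. The description of the hull by extremal functions shows that for any points $p,q$ of the hull there are $x,y\in M$ with
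\begin{equation}\label{hull}
d(x,p)+d(p,q)+d(q,y)\le d(x,y)+1.
\end{equation}

\begin{thm}[Genevois--Horbez \cite{GH}]\label{GH}
If a finitely generated group has infinitely many ends or is non-elementary hyperbolic, then its automorphism group is acylindrically hyperbolic.
\end{thm}

\paragraph{Dirichlet functions.}
Fix a finite symmetric generating set $S\not\ni1$ such that the Cayley graph $X$ becomes simply connected when its triangles are filled in. For $f\colon G\to\mathbb R$ let $\En(f)=\|df\|_2^2$, the sum being taken over the edges of $X$, and let $D=\{f\mid\En(f)<\infty\}$. A function $f$ lies in $D$ if and only if $x\mapsto f(xg)-f(x)$ is square-summable for every $g\in G$. Thus $\Gamma$ acts on $D$ by $\gamma f=f\circ\gamma^{-1}$, and $\iota_gf$ agrees modulo $\ell^2(G)$ with the left translate $gf$.

Since $\bt(G)>0$, we have $D\ne\mathbb R+\ell^2(G)$ \cite{BV}. By non-amenability, there is $\kappa\ge1$ such that $\|\phi\|_2\le\kappa\En(\phi)^{1/2}$ for $\phi\in\ell^2(G)$. Hence each class $f+\ell^2(G)$ contains a unique function $\bar f$ of least energy. It is harmonic, depends linearly on $f$, and satisfies
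\begin{equation}\label{gap}
\|f-\bar f\|_\infty\le\kappa\,\En(f)^{1/2}.
\end{equation}
For $\alpha\in\Gamma$, let $X_\alpha$ be the Cayley graph with respect to $\alpha(S)$. Its energy is $\En_\alpha(f)=\En(\alpha^{-1}f)$. We put
$$
N_\alpha(f)=\min\{\En_\alpha(f+\phi)^{1/2}\mid\phi\in\ell^2(G)\}.
$$
This is a Hilbert seminorm, and left translations act on the associated Hilbert space by a subrepresentation of a multiple of the regular representation $\lambda$.

For $x,y\in G$, let $v_{xy}\in D$ be the function determined by
\begin{equation}\label{pot}
v_{xy}(x)=0,\qquad \langle dv_{xy},df\rangle=f(y)-f(x)\quad\text{for all }f\in D.
\end{equation}
The number $R(x,y)=\En(v_{xy})=v_{xy}(y)$ is the \emph{free effective resistance} (see \cite[Chapter 9]{LyP}). We recall its basic properties, writing $v=v_{xy}$.
\begin{enumerate}
\item[(R1)] Each non-empty set $\{v>t\}$ is connected and contains $y$. Each non-empty set $\{v<t\}$ is connected and contains $x$.
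\item[(R2)] $R$ is a left-invariant metric, $v(z)$ is the Gromov product $(y|z)_x$ with respect to $R$, and $|dv|\le1$ on every edge.
\item[(R3)] The truncation of $v$ to an interval of length $\ell$ has energy at most $\ell$.
\end{enumerate}
Indeed, if a component $A$ of $\{v>t\}$ missed $y$, then for $f=(v-t)\mathbf 1_A$ we would have $\langle dv,df\rangle>0\ge f(y)-f(x)$. This gives (R1), whence $0\le v\le R(x,y)$. Polarization gives $2v(z)=R(x,y)+R(x,z)-R(y,z)$, and (R2) follows because $R\le1$ on edges. Finally, a truncation $f$ of $v$ satisfies $\En(f)\le\langle dv,df\rangle$, which gives (R3).

\paragraph{Negligible subgroups.}
Let $\U\supset\ell^2(G)$ be the algebra of operators affiliated with the group von Neumann algebra of $G$. For $H\le G$, we have $H^1(H,\U)=0$ if and only if $\bt(H)=0$. The right $\U$-module of $H$-invariant vectors in $\U$ has dimension $1/|H|$, and a submodule of $\U$ of dimension zero is trivial. For these facts see \cite[Sections 2 and 5]{PT}.

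Each cocycle $c\in Z^1(G,\U)$ defines an affine action $\xi\mapsto\lambda(g)\xi+c(g)$ on $\U$. We call $H\le G$ \emph{negligible} if it has a fixed point in each of these actions. Amenable subgroups are negligible, and $G$ is not. If $H$ is infinite and negligible, the fixed point $\omega_H(c)$ is unique and depends $\U$-linearly on $c$. We write $H\sim H'$ if $\omega_H=\omega_{H'}$. Nested infinite negligible subgroups are equivalent. The stabilizer of the class of $H$ under conjugation is the negligible subgroup
$$
H^*=\{g\in G\mid g\text{ fixes }\omega_H(c)\text{ for every }c\}.
$$
If $H\not\sim K$, then $H^*\cap K^*$ is finite. All these notions are $\Gamma$-invariant.

\paragraph{Simplicial trees.}
Simplicial $G$-trees are assumed to be minimal. A tree \emph{dominates} another one if its vertex stabilizers are elliptic in the latter. Trees that dominate each other lie in the same \emph{deformation space}. Let $\mathcal A$ be the class of negligible subgroups. An \emph{$\mathcal A$-tree} is a tree with edge stabilizers in $\mathcal A$.

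\begin{thm}[{see \cite[Propositions 2.2 and 2.17, Theorem 6.5]{GL17}}]\label{JSJ}
Suppose that $G$ is one-ended.
\begin{enumerate}
\item[(a)] If $T,T'$ are $\mathcal A$-trees and the edge stabilizers of $T$ are elliptic in $T'$, then some $\mathcal A$-tree refines $T$ and dominates $T'$.
\item[(b)] (Dunwoody) Let $T_1,T_2,\ldots$ be $\mathcal A$-trees, each refining the previous one. There is an $\mathcal A$-tree with finitely generated vertex and edge stabilizers that admits a morphism onto $T_k$ for all large $k$.
\item[(c)] If $G$ splits over a virtually cyclic subgroup, then either its JSJ deformation space over virtually cyclic subgroups is non-trivial, or $G$ maps onto a hyperbolic $2$-orbifold group with finite kernel.
\end{enumerate}
\end{thm}

Let $G$ be one-ended, so that edge stabilizers are infinite. The relation $\sim$ is \emph{admissible} in the sense of \cite{GL11} if the following holds in every $\mathcal A$-tree.
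\begin{enumerate}
\item[(Adm)] If $A\sim B$ fix vertices $a$ and $b$, respectively, then $G_e\sim A$ for every edge $e$ of $[a,b]$.
\end{enumerate}
In this case the edges of $T$ with stabilizers in a given class form a subtree, called a \emph{cylinder}. The \emph{tree of cylinders} $T_c$ is the incidence graph of the cylinders and of the vertices of $T$ lying in at least two cylinders. It is a minimal $\mathcal A$-tree that depends only on the deformation space of $T$ \cite[Section 4]{GL11}. The stabilizer of the cylinder containing $e$ is $G_e^*$. Since $G$ is not negligible, $T_c$ is non-trivial whenever $T$ is.

\paragraph{Real trees.}
Stabilizers of arcs are understood pointwise. A subtree $Q$ of an $\mathbb R$-tree with a $G$-action is \emph{indecomposable} if, for any arcs $I,J\subset Q$, one can cover $J$ by a finite sequence of translates of $I$ in which consecutive terms share a non-degenerate arc.

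\begin{thm}\label{Rtree}
Suppose that $G$ acts on an $\mathbb R$-tree with amenable arc stabilizers and no global fixed point. Then it has a minimal action with the same properties on an $\mathbb R$-tree $T$ dual to a finite foliated $2$-complex {\rm\cite{LP}}. Moreover, the following hold.
\begin{enumerate}
\item[(a)] {\rm(Imanishi; see \cite[Section 1, especially Proposition 1.25]{Gui})} $T$ has a transverse covering by finitely many orbits of subtrees, called pieces. Each piece is an arc or an indecomposable subtree dual to a minimal component of the foliation. If $Q\ne T$ is a piece, the skeleton of the covering gives a non-trivial splitting of $G$ over a subgroup of the stabilizer of $Q$.
\item[(b)] {\rm(\cite[Theorem 9.5]{BF})} If the arc stabilizers of $T$ are finite of bounded order, then $G$ splits over a finite or virtually cyclic subgroup.
\end{enumerate}
\end{thm}

In (b), the case where $T$ is a line does not occur, since $G$ is non-amenable.

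\section{Proofs}

We begin by showing that the WPD condition need only be checked for inner automorphisms. The idea of encoding a generating set in a single axis is in the spirit of \cite{Gen,GH}.

\begin{lem}\label{WPD}
Let $\Gamma$ act on a geodesic hyperbolic space. If the induced action of $G$ has a loxodromic WPD element, then $\Gamma$ is acylindrically hyperbolic.
\end{lem}

\begin{proof}
Let $u$ be such an element and $o$ a base point. The set $\{z\in G\mid zu^+=u^-\}$ is either empty or a non-trivial coset of the stabilizer of $u^+$. In the latter case this stabilizer has index at least $3$, as $G$ does not preserve $\{u^+,u^-\}$. Hence the complement of this set generates $G$, and we can choose generators $z_1=1,z_2=u,z_3,\ldots,z_m$ with $z_ju^+\ne u^-$. For large $N$, put
$$
h_0=1,\qquad h_j=h_{j-1}u^Nz_j,\qquad W=h_m,\qquad \Omega=\{h_jo,\ h_ju^No\mid 0\le j\le m\}.
$$
The elements $h_j$ generate $G$. The Gromov products $(u^{-N}o\,|\,z_ju^No)_o$ are bounded independently of $N$. By the local-to-global principle, $W$ is loxodromic, and for $k\ge2$ the set $W^k\Omega$ lies in a neighborhood of $[o,W^{2k}o]$ whose radius depends on neither $N$ nor $k$.

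Given $r$, take $k$ large. An element $\gamma\in\Gamma$ that moves $o$ and $W^{2k}o$ by at most $r$ shifts the middle part of this geodesic along itself by some $t(\gamma)\in[-r,r]$, up to an error depending only on the hyperbolicity constant. If $|t(\gamma)-t(\gamma')|\le1$, then $\gamma^{-1}\gamma'$ moves each point of $W^k\Omega$ by at most a constant $C$ independent of $N$ and $r$. So $W$ is WPD in $\Gamma$ provided that only finitely many $\gamma\in\Gamma$ move each point of $\Omega$ by at most $C$.

For such $\gamma$, the element $h_j^{-1}\gamma(h_j)\in G$ acts as $h_j^{-1}\gamma h_j\gamma^{-1}$. It therefore moves $o$ and $u^No$ by at most $2C$. If $N$ was chosen large enough, this leaves finitely many possibilities for each $\gamma(h_j)$, and hence for $\gamma$. Finally, $\Gamma$ is not virtually cyclic, as $\Inn(G)$ is non-amenable.
\end{proof}

\subsection{The resistance metric}

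The next lemma is a discrete length--area argument. Part (b), which compares two different markings, is the key to the bounded case.

\begin{lem}\label{cross}
Let $\e=1/(20|S|)$, $\alpha,\beta\in\Gamma$, and $f,h\in D$. Let $A_0,A_1\subset G$ be connected in $X_\alpha$, and let $B_0,B_1\subset G$ be connected in $X_\beta$. Suppose that $f=i$ on $A_i$ and $h=j$ on $B_j$.
\begin{enumerate}
\item[(a)] If $\alpha=\beta=1$ and $\En(f),\En(h)\le\e$, then one of the four sets $A_i\cap B_j$ is empty.
\item[(b)] If $G$ is one-ended and $\En_\alpha(f)$, $\En_\beta(h)$, $N_\beta(f)^2$, $N_\alpha(h)^2$ are at most $\e$, then one of these four sets is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F\colon G\to\mathbb R^2$ be a map whose coordinates have energy at most $\e$. Extend $F$ affinely to the edges and triangles of $X$. Each edge lies in at most $|S|$ triangles, so the image has area at most $2\e|S|=1/10$. For $z$ outside the image, simple connectivity provides a continuous real-valued branch $\theta$ of $\arg(F-z)$.

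(a) Take $F=(f,h)$ and $z\in(0,1)^2$ outside the image. Suppose that $x_{ij}\in A_i\cap B_j$ for all $i,j$. Join $x_{00},x_{10},x_{11},x_{01},x_{00}$ successively by paths in $B_0,A_1,B_1,A_0$. The images of these paths lie in the four lines bounding the unit square. Hence $\theta$ increases by $2\pi$ along a closed path, which is absurd.

(b) Choose maps $F_\alpha=(f,h')$ and $F_\beta=(f',h)$ with $f-f',h-h'\in\ell^2(G)$ and $\En_\beta(f'),\En_\alpha(h')\le\e$. Applying the above construction in $X_\alpha$ and $X_\beta$, we obtain branches $\theta_\alpha$ and $\theta_\beta$ for all $z$ in a subset of $(0,1)^2$ of positive measure. We claim that, for almost every such $z$, the difference $\theta_\alpha(x)-\theta_\beta(x)$ has a limit as $x\to\infty$ in $G$.

Choose a finite set $K\ni1$ such that each element of $\alpha(S)$ is joined to $1$ by a path of $X_\beta$ with vertices in $K$. The function
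$$
r(x)=\sum_{g\in K}\big(|F_\alpha(xg)-F_\alpha(x)|+|F_\beta(xg)-F_\alpha(x)|\big)
$$
is square-summable. By the Borel--Cantelli lemma, for each $n$ almost every $z$ lies in only finitely many of the discs with center $F_\alpha(x)$ and radius $nr(x)$. Thus $r(x)/|F_\alpha(x)-z|\to0$ for almost every $z$. For such $z$, the distance from $\theta_\alpha-\theta_\beta$ to $2\pi\mathbb Z$ tends to $0$ at infinity, and so do the increments of $\theta_\alpha-\theta_\beta$ along the edges of $X_\alpha$. Since $G$ is one-ended, the claim follows.

If all four sets are infinite, let the points $x_{ij}\in A_i\cap B_j$ tend to infinity. Both $F_\alpha(x_{ij})$ and $F_\beta(x_{ij})$ tend to $(i,j)$. Join the points as in (a), using paths of $X_\alpha$ in $A_i$ and paths of $X_\beta$ in $B_j$. Add the increments of $\theta_\alpha$ along the former paths to the increments of $\theta_\beta$ along the latter. As in (a), the sum tends to $2\pi$. By the claim it tends to $0$, a contradiction.
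\end{proof}

\begin{lem}\label{hyp}
The metric $R$ satisfies the four-point condition.
\end{lem}

\begin{proof}
Suppose that $R(x,y)+R(z,t)$ exceeds both $R(x,z)+R(y,t)$ and $R(x,t)+R(y,z)$ by more than $2/\e$. By (R2),
$$
v_{xz}(y)-v_{xz}(t)>1/\e\qquad\text{and}\qquad v_{xt}(y)-v_{xt}(z)>1/\e.
$$
Truncate $v_{xz}$ to an interval of length $1/\e$ lying strictly between its values at $t$ and $y$, and rescale the result to $[0,1]$. By (R1) and (R3), we obtain a function of energy at most $\e$ that equals $0$ on a connected set containing $x,t$ and equals $1$ on a connected set containing $y,z$. In the same way, $v_{xt}$ yields a function separating $x,z$ from $y,t$. This contradicts Lemma \ref{cross}(a).
\end{proof}

Let $(Y,d)$ be the injective hull of $(G,R)$. For $\gamma\in\Gamma$, put
$$
L(\gamma)=\inf_{p\in Y}\max_{s\in S}d(p,\gamma(s)p).
$$

\begin{lem}\label{seg}
Let $\Sigma\subset G$ be a finite set generating a non-amenable subgroup. There is $C$ such that the following holds for all $\gamma\in\Gamma$, $r\ge1$, and $p,q\in Y$. If every element of $\gamma(\Sigma)$ moves $p$ and $q$ by at most $r$, then $d(p,q)\le Cr$.
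\end{lem}

\begin{proof}
Let $\ell=d(p,q)$, choose $x,y\in G$ as in (\ref{hull}), and let $v=v_{xy}$. Let $f$ be the truncation of $v-d(x,p)$ to $[0,\ell]$. Then $f(x)=0$ and $f(y)\ge\ell-1$. By (R2) and tree approximation, $f(z)$ differs from $(q|z)_p$ by a constant depending only on $Y$. Hence there is $C_1$, depending only on $Y$, such that for $m=C_1r$ we have
$$
\|f-gf\|_\infty\le m-2\qquad\text{for all }g\in\gamma(\Sigma)\cup\{1\}.
$$
We may assume that $\ell\ge4m$. Let $h$ be the truncation of $f$ to $[m,\ell-m]$. If $d(gh)\ne0$ on an edge, then $0<f<\ell$ at both of its endpoints, so $df=dv$ on this edge. By (\ref{pot}),
$$
\langle df,d(gh)\rangle=\langle dv,d(gh)\rangle=(gh)(y)-(gh)(x)=\ell-2m.
$$
Since $\En(f),\En(h)\le\ell$, we obtain $\|df-d(gh)\|_2^2\le4m$ and $\|dh\|_2\ge\sqrt\ell/2$. Using the first inequality for both $g$ and $1$, we get
$$
\|g\,dh-dh\|_2\le4\sqrt m\le8\sqrt{m/\ell}\,\|dh\|_2\qquad\text{for all }g\in\gamma(\Sigma).
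$$
The group $\langle\Sigma\rangle$ acts on square-summable $1$-forms, through $\gamma$, by a subrepresentation of a multiple of its regular representation. By non-amenability, $m/\ell$ is bounded below by a positive constant depending only on $\Sigma$.
\end{proof}

\begin{lem}\label{drift}
\begin{enumerate}
\item[(a)] For every $g\in G$ there is $C_g$ such that $N_\gamma(v_{1g})^2\le C_gL(\gamma)$ for all $\gamma\in\Gamma$.
\item[(b)] There are $a,b\in G$ freely generating a subgroup that is quasi-isometrically embedded in $(G,R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $dv_{xz}=dv_{xy}+dv_{yz}$, it suffices to prove (a) for $v=v_{1s}$ with $s\in S$. By (\ref{pot}) and left invariance, $v(xy)-v(x)=v_{1y}(x^{-1}s)-v_{1y}(x^{-1})$. Thus $\sum_x|v(xy)-v(x)|^2\le2R(1,y)$. Let $f=v+\phi$, where $\phi\in\ell^2(G)$, be the representative that is harmonic on $X_\gamma$. Let $Z_n$ be the simple random walk on $X_\gamma$ started at $1$. For each $x$ the sequence $f(xZ_n)$ is a martingale, so
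\begin{equation}\label{mart}
\frac{2n}{|S|}N_\gamma(v)^2=\mathbb E\sum_{x\in G}|f(xZ_n)-f(x)|^2\le4\,\mathbb E\,R(1,Z_n)+8\|\phi\|_2^2.
\end{equation}
For every $p\in Y$ we have $R(1,Z_n)\le2d(1,p)+n\max_{s'\in S} d(p,\gamma(s')p)$. Dividing by $n$ and letting $n\to\infty$ proves (a).

If $R$ were bounded, (\ref{mart}) would give $v_{xy}\in\mathbb R+\ell^2(G)$ for all adjacent $x,y$. By (\ref{pot}), the forms $dv_{xy}$ span a dense subspace of $dD$, while $d\ell^2(G)$ is closed. This contradicts $D\ne\mathbb R+\ell^2(G)$. So the orbits of $G$ in $Y$ are unbounded. No subgroup of index at most $2$ fixes a point of $\partial Y$, since its generators would move the endpoints of arbitrarily long segments by a bounded amount, contrary to Lemma \ref{seg}. By Gromov's classification of actions on hyperbolic spaces, $G$ contains two independent loxodromic elements. Sufficiently large powers of them satisfy (b).
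\end{proof}

\subsection{Bounded displacement}

The following lemma adapts the annulus systems of \cite{Bow} to our setting. Let $\mathcal F$ be a family of functions from a set $\Omega$ to $[0,1]$, closed under $f\mapsto1-f$. We say that $f,h\in\mathcal F$ \emph{cross} if $(f,h)$ takes all four values in $\{0,1\}^2$. We write $f\prec h$ if $f=1$ wherever $h>0$; this relation is transitive. For $A,B\subset\Omega$, let $[A|B]$ be the supremum of the lengths $k$ of chains $f_1\prec\dots\prec f_k$ in $\mathcal F$ that \emph{separate} $A$ from $B$, meaning that $f_i=0$ on $A$ and $f_i=1$ on $B$. Put $\rho(x,y)=[x|y]$. This function is symmetric.

\begin{lem}\label{chain}
Suppose that no two members of $\mathcal F$ cross and that $\rho$ is finite. Then the function equal to $\rho+1$ off the diagonal and to $0$ on it is a metric satisfying the four-point condition.
\end{lem}

\begin{proof}
At any given point, at most one member of a chain takes a value in $(0,1)$. This gives $\rho(x,y)\le\rho(x,z)+\rho(z,y)+1$, so we have a metric.

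For distinct $x,y,z,t$, put $m_x=[x|yzt]$, and similarly for the other points. We claim that
\begin{equation}\label{tree}
\big|\rho(x,y)-\big(m_x+m_y+[xz|yt]+[xt|yz]\big)\big|\le4.
\end{equation}
Since there are no crossings, at most one of $[xy|zt]$, $[xz|yt]$, $[xt|yz]$ is non-zero. So (\ref{tree}) implies the four-point condition.

To bound $\rho(x,y)$ from above, delete from a chain separating $x$ from $y$ the members that take a value in $(0,1)$ at $z$ or $t$. There are at most two of them. Then sort the remaining members by their values at $z$ and $t$.

For the lower bound, assume that $[xt|yz]=0$, and take chains realizing $[x|yzt]$, $[xz|yt]$, $[xzt|y]$, in this order. Let $f_1\prec\dots\prec f_k$ be one of them and $h_1\prec h_2\prec\cdots$ a later one. The pair $(f_k,h_1)$ takes the values $(0,0)$, $(1,0)$, $(1,1)$ on our four points, so it omits $(0,1)$. Therefore
$$
h_2>0\ \Longrightarrow\ h_1=1\ \Longrightarrow\ f_k>0\ \Longrightarrow\ f_{k-1}=1,
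$$
that is, $f_{k-1}\prec h_2$. Thus the three chains can be concatenated after deleting at most four members.
\end{proof}

\begin{prop}\label{bounded}
If $G$ is one-ended and $L$ is bounded on $\Gamma$, then $\Gamma$ is acylindrically hyperbolic.
\end{prop}

\begin{proof}
Put $\|f\|_*=\sup_{\gamma\in\Gamma}N_\gamma(f)$. This quantity is $\Gamma$-invariant and depends only on the class of $f$ modulo $\ell^2(G)$. By Lemma \ref{drift}(a), it is finite for all the functions $v_{1g}$.

\smallskip
\emph{Step 1: a function of small energy in all markings.} Take $a,b$ from Lemma \ref{drift}(b), and put
$$
g_0=1,\qquad g_j=g_{j-1}a^jb^j,\qquad W=g_n,\qquad w=v_{1W}/R(1,W).
$$
There are constants $c,C>0$ independent of $n$ such that $R(1,W)\ge cn^2$ and $(1|W^2)_W\le C$. The elements $a^jb^j$, $j\ge1$, are freely independent, and hence so are $g_1,\ldots,g_n$. By \cite{AO}, we have $\|\sum_{j\in J}\lambda(g_j)\|\le3\sqrt n$ for every $J\subset\{0,\ldots,n\}$. Now
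$$
dv_{1W}=\sum_{i=0}^{n-1}\ \sum_{j=i+1}^n\big(g_{j-1}a^i\,dv_{1a}+g_jb^{-i-1}\,dv_{1b}\big).
$$
Applying the norm estimate to each inner sum in each seminorm $N_\gamma$, we obtain
$$
\|v_{1W}\|_*\le3n^{3/2}\big(\|v_{1a}\|_*+\|v_{1b}\|_*\big).
$$
Thus both $\|w\|_*$ and $\En(w)=1/R(1,W)$ tend to $0$ as $n\to\infty$. Fix $\eta>0$ with $100\eta^2\le\e$ and $100\kappa\eta\le1$. Fix $n$ so large that $\|w\|_*\le\eta$, $\En(w)\le\eta^2$, and
\begin{equation}\label{nest}
\{Ww>0.35\}\cap\{w<0.65\}=\emptyset.
\end{equation}
The last condition holds for large $n$ by (R2) and Lemma \ref{hyp}. Indeed, if $(W^2|z)_W>0.35R(1,W)$, then $(1|z)_W$ is bounded independently of $n$, while $v_{1W}(z)=R(1,W)-(1|z)_W$.

\smallskip
\emph{Step 2: a family without crossings.} For $f\in D$, define $\widehat f\colon\Gamma\to\mathbb R$ by $\widehat f(\gamma)=\overline{\gamma^{-1}f}\,(1)$. This function depends only on the class of $f$ modulo $\ell^2(G)$, and
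$$
\widehat{\alpha f}(\gamma)=\widehat f(\alpha^{-1}\gamma),\qquad \widehat f(\iota_g)=\bar f(g).
$$
We shall use the following observation.
\begin{enumerate}
\item[$(*)$] Suppose that $\|f\|_*,\|h\|_*\le\eta$ and that $\{f<s+0.05\}\cap\{h<t+0.05\}$ is finite. Then no $\gamma\in\Gamma$ satisfies both $\widehat f(\gamma)\le s$ and $\widehat h(\gamma)\le t$.
\end{enumerate}
To see this, let $\psi(\sigma,\tau)=\max\{0,\min\{s+0.05-\sigma,\ t+0.05-\tau\}\}$. The function $\psi(\overline{\gamma^{-1}f},\overline{\gamma^{-1}h})$ has energy at most $2\eta^2$. It lies in $\ell^2(G)$, because $\psi$ is Lipschitz and $\psi(f,h)$ has finite support. By (\ref{gap}), its value at $1$ is less than $0.05$, which proves $(*)$.

Let $\chi\colon\mathbb R\to[0,1]$ be equal to $0$ on $(-\infty,0.4]$, equal to $1$ on $[0.6,\infty)$, and affine in between. Let $\mathcal F$ consist of the functions $\chi\circ\widehat u$ on $\Omega=\Gamma$, where $u=\alpha w$ or $u=1-\alpha w$ for some $\alpha\in\Gamma$. This family is invariant under left translations and under $f\mapsto1-f$.

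Given $\alpha,\beta\in\Gamma$, truncate $\alpha w$ and $\beta w$ to $[0.45,0.55]$ and rescale them to $[0,1]$. By (R1), the sets $\{\alpha w<0.45\}$ and $\{\alpha w>0.55\}$ are connected in $X_\alpha$, and likewise for $\beta$. The four quantities in Lemma \ref{cross}(b) are at most $100\eta^2\le\e$. Hence one of the four intersections of these sets is finite. By $(*)$, no two members of $\mathcal F$ cross.

\smallskip
\emph{Step 3: $\rho$ is finite.} Let the functions $\chi\circ\widehat u_i$, $1\le i\le k$, form a chain separating $1$ from $\gamma$. Their pullbacks to $G$ under $\iota$ are the functions $\phi_i=\chi\circ\bar u_i$, which have energy at most $25\eta^2$. In particular, $|d\phi_i|<1$. So if $d\phi_i\ne0$ on an edge, then $\phi_i\in(0,1)$ at one of its endpoints. For a given edge this happens for at most two values of $i$. Therefore $\Phi=\sum_i\phi_i$ satisfies $\En(\Phi)\le50\eta^2k$ and $\Phi(1)=0$. Since $\En_\gamma$ is bounded by a multiple of $\En$, applying (\ref{gap}) to $\gamma^{-1}\Phi$ gives
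$$
\widehat\Phi(\gamma)\le C_\gamma\sqrt k,
$$
where $C_\gamma$ does not depend on the chain.

On the other hand, $\gamma^{-1}\phi_i$ is congruent modulo $\ell^2(G)$ to $\chi\circ\overline{\gamma^{-1}u_i}$. The latter function has energy at most $25\eta^2$ and equals $1$ at the identity. By (\ref{gap}), $\widehat\phi_i(\gamma)\ge1/2$. Thus $k/2\le C_\gamma\sqrt k$, and $k$ is bounded.

By Lemma \ref{chain}, $\Gamma$ carries a left-invariant metric that differs from $\rho$ by at most $1$ and satisfies the four-point condition. So $\Gamma$ acts on a geodesic hyperbolic space, namely the injective hull of this metric.

\smallskip
\emph{Step 4: a WPD element of $G$.} Let $f_j=\chi\circ\widehat{W^jw}\in\mathcal F$, and write $g$ for $\iota_g$ in the arguments of $f_j$ and $\rho$. By (\ref{nest}) and $(*)$, applied to $1-Ww$ and $w$, we have $f_j\prec f_{j+1}$. By (\ref{gap}), $f_j(W^j)=0$ and $f_j(W^{j+1})=1$. Hence $f_j(W^k)=0$ for $k\le j$ and $f_j(W^k)=1$ for $k>j$. In particular, $\rho(1,W^k)\ge k$, so $W$ is loxodromic.

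Let $r\in\mathbb N$ and $k\ge2r+3$. Suppose that $g\in G$ satisfies $\rho(1,g)\le r$ and $\rho(W^k,gW^k)\le r$. Then $f_{r+1}(g)=0$, as otherwise $f_0,\ldots,f_r$ would separate $1$ from $g$. Similarly, $f_{r+1}(gW^k)=1$, as otherwise $f_{r+2},\ldots,f_{k-1}$ would separate $gW^k$ from $W^k$. The function $g\mapsto f_{r+1}(gW^k)-f_{r+1}(g)$ is square-summable, so there are only finitely many such $g$. It remains to apply Lemma \ref{WPD}.
\end{proof}

\subsection{Unbounded displacement}

The limiting action on an $\mathbb R$-tree need not be stable. The next lemma deals with the pieces to which Theorem \ref{Rtree}(b) does not apply.

\begin{lem}\label{piece}
Let $T$ be as in Theorem \ref{Rtree} and let $Q$ be an indecomposable piece. Suppose that for every $m$ some arc of $Q$ is fixed by at least $m$ elements. Then the stabilizer of $Q$ is negligible.
\end{lem}

\begin{proof}
Let $\zeta$ be a one-sided germ of an arc in a translate of $Q$. The union of the stabilizers of the arcs representing $\zeta$ is amenable, and it is infinite by indecomposability. Denote its fixed point map by $\omega_\zeta\colon Z^1(G,\U)\to\U$. By the \emph{rank} of a $\U$-linear map we mean the dimension of its image. If $\zeta$ and $\zeta'$ lie in an arc fixed by a subgroup with at least $m$ elements, then $\omega_\zeta-\omega_{\zeta'}$ takes values in the invariant vectors of this subgroup. So it has rank at most $1/m$. Note also that the kernel of $\omega_{g\zeta}-\omega_{g\zeta'}=\lambda(g)(\omega_\zeta-\omega_{\zeta'})$ does not depend on $g\in G$.

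The minimal component dual to $Q$ is described by a finite system of partial isometries of a disjoint union $\Delta$ of finitely many arcs in translates of $Q$. The isometries are induced by elements of $G$, and every interior point has a dense orbit under their restrictions to the interiors of their domains \cite[Theorem 3.1]{GLP}. For every $m$, some subarc of $\Delta$ is fixed by at least $m$ elements. The same then holds for a neighborhood of any point of $\Delta$, by density at interior points and by indecomposability at endpoints. By compactness, it holds for all sufficiently short subarcs of $\Delta$.

Passing to a minimal component of the orientation cover, we may assume that the isometries preserve orientation. By Gaboriau's theorem \cite{Gab}, we can restrict them to subintervals, without changing the orbits, so that all but countably many orbit graphs are trees. The lengths of the domains then add up to the length of $\Delta$ \cite[Section 6]{GLP}. Thus these trees have mean degree $2$, and almost all of them have at most two ends \cite[Theorem 6.2]{AL}. Fix such an orbit that avoids the endpoints of $\Delta$. It is exhausted by finite subtrees $A$, each joined to the rest of the orbit by at most two edges.

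Given $m$, take $A$ so dense that any two consecutive points of $A$ lie in the interior of an arc fixed by at least $m$ elements. For $t\in A$, let $t^+$ be the next point of $A$ in the same component of $\Delta$, if there is one. Let $\omega_t$ correspond to the right germ at $t$. Call an edge $(t,\psi(t))$ of $A$ \emph{good} if $t^+$ exists, the isometry $\psi$ is defined on $[t,t^+]$, and $\psi(t^+)=\psi(t)^+$. If the edge is not good, then one of the following occurs:
\begin{itemize}
\item $t$ is the last point of $A$ in the domain of $\psi$;
\item $\psi(t^+)\notin A$;
\item $\psi(t)^+$ lies in the range of $\psi$ and its preimage is not in $A$.
\end{itemize}
In the last two cases, $t$ is determined by $\psi$ and an edge leaving $A$. Hence the number of edges that are not good is bounded independently of $A$ and $m$.

The kernel of $\omega_t-\omega_{t^+}$ does not change along good edges. Since $A$ is connected, there are at most $C$ different kernels, where $C$ is independent of $m$. Their intersection has codimension at most $C/m$. On this intersection, the maps $\omega_t$ agree for all $t\in A$ in a given component of $\Delta$. Consequently, for any two germs $\zeta,\zeta'$ in the same component $I$ of $\Delta$, the rank of $\omega_\zeta-\omega_{\zeta'}$ is at most $(C+2)/m$. As $m$ is arbitrary, $\omega_\zeta=\omega_{\zeta'}$.

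Thus $\omega_\zeta$ is constant on each translate of $I$. By indecomposability, it is constant on $Q$. Its value at a cocycle $c$ is a fixed point of the stabilizer of $Q$ in the affine action defined by $c$.
\end{proof}

\begin{prop}\label{split}
If $L$ is unbounded on $\Gamma$, then $G$ splits over a negligible subgroup.
\end{prop}

\begin{proof}
Choose $\gamma_n$ with $L(\gamma_n)\to\infty$. Let $G$ act on $Y$ through $\gamma_n$, divide the metric by $L(\gamma_n)$, and choose base points that almost realize the infimum defining $L(\gamma_n)$. The ultralimit is an $\mathbb R$-tree on which $G$ acts without a global fixed point \cite{Bes,Pau}. Suppose that a finite set $\Sigma\subset G$ fixes an arc in this tree. Then, along the ultrafilter, there are segments in $Y$ of length comparable to $L(\gamma_n)$ whose endpoints are moved by $o(L(\gamma_n))$ under $\gamma_n(\Sigma)$. By Lemma \ref{seg}, $\langle\Sigma\rangle$ is amenable. So arc stabilizers are amenable, and we can take $T$ as in Theorem \ref{Rtree}.

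If some piece has negligible stabilizer, then this piece is not all of $T$, and Theorem \ref{Rtree}(a) gives the splitting. This covers the pieces that are arcs, whose stabilizers are amenable, and the pieces considered in Lemma \ref{piece}. In the remaining case the arc stabilizers of $T$ are finite of bounded order, and we apply Theorem \ref{Rtree}(b).
\end{proof}

To make the splitting invariant, we need two properties of negligible subgroups. Both are obtained by localizing a cocycle at a vertex of the tree.

\begin{lem}\label{cyl}
Suppose that $G$ is one-ended. Then $\sim$ is admissible. Moreover, if $P$ is a finitely generated infinite negligible subgroup that is not virtually cyclic, then $P^*$ is elliptic in $T_c$ for every non-trivial $\mathcal A$-tree $T$.
\end{lem}

\begin{proof}
Let $A,B,a,b$ be as in (Adm), and consider the $G$-set
$$
\mathcal O=G\sqcup E(T)\sqcup G/A\sqcup G/B.
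$$
We place its elements in $T$ equivariantly: $g$ at $gt_0$ for a fixed vertex $t_0$, an edge at its midpoint, $gA$ at $ga$, and $gB$ at $gb$. A cocycle $c$ gives a map $\omega\colon\mathcal O\to\U$, equivariant for the affine action, which sends $g\in G$ to $c(g)$ and any other element to the fixed point of its stabilizer.

The group $G$ is finitely generated and has finitely many orbits in $\mathcal O$. So there are projections $p_n\nearrow1$ such that, for the cocycles $cp_n$, the map $\omega$ takes values in $\ell^2(G)$. Call cocycles with this property \emph{tame}. Tameness is preserved by right multiplication by elements of $G$. Hence, to prove that $\omega(o)=\omega(o')$ for all cocycles, it suffices to prove that $f(o)=f(o')$ for all tame cocycles, where $f(o)$ denotes the coefficient of $\omega(o)$ at $1$.

For a tame cocycle, the function $f$ has the following property:
\begin{equation}\label{l2}
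\sum_{g\in G}|f(go)-f(go')|^2<\infty\qquad\text{for all }o,o'\in\mathcal O.
\end{equation}
Conversely, let $f'\colon\mathcal O\to\mathbb C$ satisfy (\ref{l2}). The formula $\omega'(o)(x)=f'(x^{-1}o)-f'(x^{-1})$ defines a map $\omega'\colon\mathcal O\to\ell^2(G)$. Its restriction to $G$ is a cocycle, and $\omega'$ is equivariant for the corresponding affine action. Since $A\sim B$, it follows that $f'(A)=f'(B)$.

For a vertex $t$ of $T$, define $f_t(o)=f(o)$ if $o$ is placed at $t$. Otherwise let $f_t(o)=f(e)$, where $e$ is the edge at $t$ that points towards $o$. Given distinct $o,o'$, let $o=o_0,o_1,\ldots,o_k=o'$ be the sequence obtained by inserting, in order, the edges that lie strictly between them. The terms $o_i$ and $o_{i+1}$ meet at a vertex $t_i$, and these vertices are distinct. We have
$$
f_t(go)-f_t(go')=\begin{cases}f(go_i)-f(go_{i+1})&\text{if }gt_i=t,\\0&\text{if there is no such }i.\end{cases}
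$$
So $f_t$ satisfies (\ref{l2}), and therefore $f_t(A)=f_t(B)$. Taking $o=A$, $o'=B$, $g=1$, and $t=t_i$, we obtain $f(o_i)=f(o_{i+1})$ for all $i$. This proves (Adm).

We turn to the second claim. Suppose first that an infinite subgroup $A\le P$ fixes a vertex $a$. For $g\in P^*$ we have $gAg^{-1}\sim A$, so all edge stabilizers of $[a,ga]$ are equivalent to $P$. Hence $P^*$ fixes $a$ or stabilizes a cylinder. In both cases it is elliptic in $T_c$.

Otherwise $P$ acts with finite vertex stabilizers. It is then virtually free and non-amenable, and it contains a hyperbolic element $u$. Let $e_-,e_+$ be consecutive edges of the axis of $u$, meeting at a vertex $t$. Define $f$ and $f_t$ as above, with $\mathcal O=G\sqcup E(T)$, and let $c_t$ be the $\ell^2(G)$-valued cocycle given by $f_t$. Since $P$ is negligible, there is $\xi\in\U$ such that $c_t(h)=\xi-\lambda(h)\xi$ for all $h\in P$. By non-amenability, the sum of the operators $(1-\lambda(h))^*(1-\lambda(h))$ over a finite generating set of $P$ has a bounded inverse. Thus $\xi\in\ell^2(G)$, and
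$$
f_t(h)-f_t(1)=\xi(1)-\xi(h^{-1})
$$
has a limit as $h\to\infty$ in $P$. For large $n$, the values $f_t(u^{\pm n})$ are $f(e_\pm)$, so $f(e_-)=f(e_+)$. It follows that the axis of $u$ lies in a single cylinder. The stabilizer of this cylinder meets $P^*$ in an infinite subgroup, since both contain $u$. Therefore it equals $P^*$.
\end{proof}

\begin{prop}\label{canon}
If $G$ is one-ended and splits over a negligible subgroup, then $\Gamma$ is acylindrically hyperbolic.
\end{prop}

\begin{proof}
By Theorem \ref{GH}, we may assume that $G$ is not hyperbolic. We first find a non-trivial $\mathcal A$-tree whose deformation space is $\Gamma$-invariant. If $G$ splits over a virtually cyclic subgroup, Theorem \ref{JSJ}(c) provides one.

Suppose that there is no such splitting. By Theorem \ref{JSJ}(b), applied to a constant sequence, every edge stabilizer $G_e$ of an $\mathcal A$-tree contains a finitely generated edge stabilizer of some $\mathcal A$-tree. The latter is infinite and not virtually cyclic. By Lemma \ref{cyl}, $G_e^*$ is elliptic in all trees of cylinders.

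Let $U_1,U_2,\ldots$ be a list, possibly with repetitions, of all non-trivial $\mathcal A$-trees with finitely generated vertex and edge stabilizers. Using Theorem \ref{JSJ}(a), we construct successive refinements $T_1,T_2,\ldots$ such that $T_k$ dominates $(U_k)_c$. By Theorem \ref{JSJ}(b), some tree $V$ in our list dominates all the trees $(U_k)_c$. Each vertex stabilizer of $V_c$ is either a vertex stabilizer of $V$ or of the form $G_e^*$. So $V_c$ also dominates all the trees $(U_k)_c$. Since $\Gamma$ permutes the trees in the list, $V_c$ dominates all of its images under $\Gamma$. Thus its deformation space is $\Gamma$-invariant.

In either case, let $T$ be the tree of cylinders of the invariant deformation space. It is non-trivial and $\Gamma$-invariant up to equivariant isomorphism. Let $u\in G$ be hyperbolic in $T$. The axis of $u$ passes through two vertices corresponding to distinct cylinders, and their stabilizers have finite intersection. By \cite[Corollary 4.3]{MO}, $u$ is WPD for the action of $G$. In particular, this minimal action is irreducible. So the equivariant isomorphisms are unique, and the action extends to $\Gamma$. We conclude by Lemma \ref{WPD}.
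\end{proof}

\subsection{The main theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Being non-amenable, $G$ has one end or infinitely many. In the second case we use Theorem \ref{GH}. In the first case we use Proposition \ref{bounded} if $L$ is bounded, and Propositions \ref{split} and \ref{canon} if it is not.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
In a non-elementary acylindrical action on a hyperbolic space, every infinite normal subgroup acts non-elementarily \cite[Lemma 7.1]{Osi16}. By Theorem \ref{main}, every subgroup of $\Aut(G)$ containing $\Inn(G)$ is therefore acylindrically hyperbolic. If the centralizer of $G$ is finite, then $H$ maps onto such a subgroup with finite kernel. Hence $H$ is acylindrically hyperbolic \cite[Lemma 1]{MOe}.

Conversely, suppose that $H$ is acylindrically hyperbolic. Then $G$ contains a loxodromic WPD element of $H$, so the centralizer of $G$ is virtually cyclic. Being normal in $H$, it must be finite.
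\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $G$ has finite center, its centralizer in $G\rtimes_\phi\mathbb Z$ is finite exactly when no non-zero power of $\phi$ is inner.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
A group of deficiency at least $2$ has $\bt\ge1$. By Theorem \ref{main}, part (a) follows from \cite[Theorem 2.33]{DGO}. Fournier-Facio and Wade \cite{FW} proved (b) for every group $G$ such that $\Aut(G)$ is acylindrically hyperbolic and $\Inn(G)$ is infinite.
\end{proof}

Our arguments use finite presentability of the normal subgroup rather than that of the extension. They leave open the following question, a positive answer to which would contain both Corollary \ref{cor2} and the theorem of \cite{Osi15}.

\begin{prob}
Let $H$ be a finitely presented group that maps onto $\mathbb Z$ with kernel $K$. Suppose that $\bt(K)>0$ and that $K$ has finite centralizer in $H$. Is $H$ acylindrically hyperbolic?
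\end{prob}

\end{document}
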